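\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\epsilon}
\newcommand{\si}{\sigma}
\newcommand{\te}{\theta}
\newcommand{\la}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\De}{\Delta}
\newcommand{\pd}{\partial}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fh}{\mathfrak{h}}
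\newcommand{\fq}{\mathfrak{q}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand\leq\leqslant
\renewcommand\geq\geqslant

\begin{document}
\title[Soliton resolution for the fractional $\phi^4$ equation]{Soliton resolution for the fractional $\phi^4$ equation\\ via its extension to anti-de Sitter space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove soliton resolution for the Lorentz invariant equation $\Box^\al u+u^3-u=0$ on $\RR^{1+1}$, for every $\al\in(\frac12,1)$. The equation is posed through its extension to anti-de Sitter space, where it is Hamiltonian. Every solution of finite energy converges in the energy norm to a sum of kinks and antikinks with limiting velocities plus a linear wave. No smallness, symmetry, decay or spectral condition is assumed.
\end{abstract}
\maketitle

\section{Introduction}

Much of what is known about nonlinear equations for the fractional Laplacian rests on the fact that this operator is the Dirichlet-to-Neumann map of a local problem in one more variable~\cite{CaS}. A basic example is the theory of layer solutions of the fractional Allen--Cahn equation~\cite{CSM,CS}. Enciso, Gonz\'alez and Vergara~\cite{EGV} found the Lorentzian form of the extension. Let $\Box^\al$, $0<\al<1$, be the multiplier on $\RR^{1+1}$ with symbol $(\xi^2-(\tau-i0)^2)^\al$, and let $U$ be the retarded solution of
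\begin{equation}\label{bulk}
\pd_{tt}U-\pd_{xx}U-\pd_{yy}U-\frac{1-2\al}y\pd_yU=0\,,\qquad y>0\,,
\end{equation}
with trace $u=U|_{y=0}$. They showed that
\[
\Box^\al u=-c_\al\lim_{y\to0^+}y^{1-2\al}\pd_yU\,,\qquad c_\al:=2^{2\al-1}\Gamma(\al)/\Gamma(1-\al)\,.
\]
Equation~\eqref{bulk} is the Klein--Gordon equation for $y^{1-\al}U$ in the three-dimensional anti-de Sitter (AdS) half-space. The linear theory has since been carried over to asymptotically AdS spacetimes~\cite{EUW}.

The aim of this paper is to apply the extension to the nonlinear theory, and specifically to determine the long time behavior of all solutions of the fractional $\phi^4$ equation
\begin{equation}\label{phi4}
\Box^\al u+u^3-u=0\,.
\end{equation}
Since $\Box^\al$ has memory, the state of the system at a given time is the bulk field. Accordingly, we understand~\eqref{phi4} as Equation~\eqref{bulk} with the boundary condition
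\begin{equation}\label{bc}
c_\al\lim_{y\to0^+}y^{1-2\al}\pd_yU=W'(u)\,,\qquad W(u):=\tfrac14(1-u^2)^2\,,
\end{equation}
and we allow for arbitrary incoming radiation. In the AdS/CFT correspondence, conditions of this kind describe multi-trace deformations~\cite{Witten}. The problem is Hamiltonian, reversible and invariant under the Poincar\'e group of $\RR^{1+1}$. Its energy is
\[
E(U):=\frac12\|\nabla U(t)\|_{L^2_\al}^2+\int_\RR W(u(t,x))\,dx\,,
\]
where $\nabla:=\nabla_{t,x,y}$ and $L^2_\al:=L^2(\RR\times\RR_+,c_\al y^{1-2\al}dx\,dy)$. By a \emph{solution} we mean a real weak solution of~\eqref{bulk} and~\eqref{bc} with bounded energy. A \emph{linear wave} is defined in the same way with $u^2$ in place of $W(u)$, which gives the linearization at the \emph{vacua} $U\equiv\pm1$. Its energy is denoted by~$E_L$.

By~\cite[Theorem 2.4]{CS}, the equation $(-\pd_{xx})^\al K+K^3-K=0$ has an odd, strictly increasing solution with limits $\pm1$ at $\pm\infty$. Let $\cK(x,y)$ be its extension. For $\al>\frac12$ it has finite energy~$M$, and its Lorentz transforms are
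\[
\cK_v(t,x,y):=\cK(\gamma_v(x-vt),y)\,,\qquad \gamma_v:=(1-v^2)^{-1/2}\,,\quad |v|<1\,.
\]
Any translate of $\pm\cK_v$ will be called a \emph{kink} of velocity~$v$.

The soliton resolution conjecture predicts that solutions of equations of this type eventually split into solitons and linear radiation. It has been proved for integrable models (e.g.~\cite{CLL,GGM}), in the presence of damping~\cite{CMY}, and for energy-critical wave equations under symmetry assumptions that prevent the solitons from moving~\cite{DKM,JL}. For the energy-critical equation without symmetry it holds along a sequence of times~\cite{DJKM}; see~\cite{CHS} for recent progress, which includes solutions whose profile does not converge. For relativistic field equations, global attraction to solitons is listed as an open problem in~\cite{KKo}. In the classical $\phi^4$ model, asymptotic stability of the kink is known for small odd perturbations~\cite{KMM}, and small general perturbations have recently been treated for nearby potentials without a threshold resonance~\cite{CLY}. The spectral stability of kinks for the operator $\pd_{tt}+(-\pd_{xx})^\al$, which is not Lorentz invariant, is studied in~\cite{SK}.

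Our main result is that the conjecture holds for~\eqref{phi4}, for all data:

\begin{thm}\label{T.main}
Let $\frac12<\al<1$. Any initial datum of finite energy gives rise to a unique global solution~$U$. Moreover, there exist an integer $N\geq0$, velocities $-1<v_1\leq\dots\leq v_N<1$, smooth functions $x_j(t)$ and a linear wave $U_L$ such that, as $t\to+\infty$,
\begin{gather}
\dot x_j(t)\to v_j\,,\qquad x_{j+1}(t)-x_j(t)\to\infty\,,\notag\\
\Big\|\nabla U(t)-\nabla U_L(t)-\sum_{j=1}^N\si_j\,(\nabla\cK_{v_j})(0,\cdot-x_j(t),\cdot)\Big\|_{L^2_\al}\to0\,,\label{res1}\\
\Big\|u(t)-\si_0-\sum_{j=1}^N\si_j\big[1+K\big(\gamma_{v_j}(\cdot-x_j(t))\big)\big]\Big\|_{L^2\cap L^\infty(\RR)}\to0\,.\label{res2}
\end{gather}
Here $\si_0:=u(0,-\infty)\in\{\pm1\}$ and $\si_j:=(-1)^j\si_0$. The energy splits as $E(U)=M\sum_j\gamma_{v_j}+E_L(U_L)$.
\end{thm}

Let us comment on the statement. First, to the best of our knowledge this is the first complete resolution of the global solutions of a Hamiltonian, Lorentz invariant field equation into moving solitons that uses neither integrability nor symmetry. Second, it contains the asymptotic stability of the kink, with scattering, at all energies below~$3M$, and the nonexistence of breathers and wobbling kinks of any size (Corollary~\ref{C.final}). Third, both restrictions on~$\al$ are used. For $\al\leq\frac12$ the kink has infinite energy, and our estimates degenerate as $\al\to1$, so we make no claim about the classical $\phi^4$ equation.

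The mechanism is that timelike frequencies of~$u$ carry energy into AdS space, never to return. Hence the late time limits of a solution have spacelike Fourier support. This way of exploiting a continuous spectrum goes back to work of Komech and his collaborators on fields coupled to an oscillator or a particle~\cite{KS,KK}. The main new step is a rigidity theorem for these limits (Theorem~\ref{T.rigid}). It rests on two consequences of spacelike Fourier support: the spatial moments are polynomials in time, and the resolvent of~$\Box^\al$ satisfies a Carleman estimate. The equation is never linearized at a kink.

Section~\ref{S.ext} rewrites the extension problem as a family of Klein--Gordon equations and collects its basic properties. In Section~\ref{S.rad} we extract the radiation and decompose the rest into profiles. The rigidity theorem is proved in Section~\ref{S.rigid}, and Theorem~\ref{T.main} in Section~\ref{S.res}.

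\section{The nonlinear extension problem}\label{S.ext}

From now on $\frac12<\al<1$ and $\kappa:=\al-\frac12$. Implicit constants may depend on~$\al$ and on a fixed upper bound for the energy. We write $z=(t,x)$, $\De_zf:=f(\cdot+z)-f$ and $\jb z:=(1+|z|^2)^{1/2}$. In the null coordinates $p:=t+x$, $q:=t-x$, differences are denoted by $\De^p_s$ and $\De^q_r$. We set
\[
w:=|1-u^2|\,,\qquad h:=H(u)\,,\qquad H(u):=\tfrac12(3u-u^3)\,,
\]
so that $W'(u)=2(u-h)$. For bounded~$u$, Taylor's formula gives
\begin{equation}\label{Dh}
|\De_zh|\lesssim(w+|\De_zu|)\,|\De_zu|\,,\qquad |h\mp1|\lesssim|u\mp1|^2\,.
\end{equation}

\begin{lemma}\label{L.holder}
If a function $U$ has bounded energy, its trace is bounded and uniformly $\kappa$-H\"older continuous, and
\begin{equation}\label{Du}
\|\De_zu\|_{L^\infty_tL^2_x}\lesssim\min(|z|^\al,|z|^{1/2})\,.
\end{equation}
Furthermore, for some integer $n\lesssim\jb z$,
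\begin{equation}\label{chain}
|\De_zu|^2\lesssim\sum_{k=0}^nw(\cdot+kz/n)^2\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $\fh:=L^2(\RR_+,c_\al y^{1-2\al}dy)$. Averaging $V(0)=V(y)-\int_0^yV'$ over $y<R$ gives $|V(0)|^2\lesssim R^{2\al-2}\|V\|_\fh^2+R^{2\al}\|V'\|_\fh^2$. With $V=\De_zU$ and $R=|z|$ we get $\|\De_zu\|_{L^2_x}\lesssim|z|^\al$. The Besov embedding yields H\"older continuity in~$x$, and averaging over an interval of length~$|z|$ then gives $|\De_zu|\lesssim|z|^\kappa$. As $\int W(u)\,dx\lesssim1$, $u$ is bounded.

Choose $n$ so that $u$ varies by less than~$1$ in each step $z/n$. If all the values of~$w$ in~\eqref{chain} are at most~$\frac12$, then $u$ has the same sign at both ends and $|\De_zu|\leq w+w(\cdot+z)$. Otherwise~\eqref{chain} is trivial. Integrating it completes the proof of~\eqref{Du}.
\end{proof}

In particular, the limits $u(t,\pm\infty)\in\{\pm1\}$ exist and do not depend on~$t$. We call $U$ \emph{charged} if they differ and \emph{neutral} otherwise.

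We next expand in eigenfunctions in the variable~$y$, as is customary in the AdS half-space~\cite{Bachelot,DR}. Let $A$ be the Sturm--Liouville operator on~$\fh$ with quadratic form $\fq(V):=\|V'\|_\fh^2+2V(0)^2$. It is regular at~$0$ and of limit point type at~$\infty$. For $\zeta\notin(-\infty,0]$, the decaying solution of $V''+\frac{1-2\al}yV'=\zeta V$ satisfies $-c_\al y^{1-2\al}V'|_{y=0}=\zeta^\al V(0)$; this is the computation behind the formula of~\cite{EGV}. So the kernel of $(A+\zeta)^{-1}$ at $(0,0)$ is $(2+\zeta^\al)^{-1}$. By Stieltjes inversion,
\begin{equation}\label{KL}
\frac2{2+\zeta^\al}=\int_0^\infty\frac{\eta^2\,d\nu(\eta)}{\eta^2+\zeta}\,,\qquad d\nu=\varrho(\eta)\frac{d\eta}\eta\,,\qquad \varrho(\eta):=\frac{4\eta^{2\al}\sin\pi\al}{\pi|2+e^{i\pi\al}\eta^{2\al}|^2}\,.
\end{equation}
Thus $\nu$ is a probability measure and $\varrho\asymp\min(\eta^{2\al},\eta^{-2\al})$. The Weyl--Titchmarsh expansion, suitably normalized, is an isomorphism $V\mapsto a(\eta)$ with
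\[
\|V\|_\fh^2=2\int a^2\eta^{-2}\,d\nu\,,\qquad \fq(V)=2\int a^2\,d\nu\,,\qquad V(0)=\int a\,d\nu\,.
\]
It extends by continuity to all $V$ with $V'\in\fh$, because cutting off a constant at $y\asymp R$ produces an error $O(R^{-2\al})$ in~$\fq$. Since $\fq(V,1)=2V(0)$, it maps $1$ to~$1$.

If $a(t,x,\eta)$ is the transform of $U(t,x,\cdot)$, the weak form of~\eqref{bulk} and~\eqref{bc} becomes
\begin{equation}\label{modes}
(\Box+\eta^2)a=\eta^2h\,,\qquad u=\int a\,d\nu\,.
\end{equation}
Linear waves satisfy these equations with $0$ in place of~$h$. We describe the state by
\[
\ba=(a_1,a_2,a_3):=(\eta^{-1}\pd_ta,\ \eta^{-1}\pd_xa,\ a-h)\in\HH:=L^2(dx\,d\nu)^3\,.
\]
The energy, momentum and stress densities, integrated in~$y$, are
\begin{align}
e&:=\tfrac12(\|U_t\|_\fh^2+\|U_x\|_\fh^2+\|U_y\|_\fh^2)+W(u)=\int|\ba|^2d\nu+\tfrac14(1-u^2)^3\,,\notag\\
\fp&:=-\langle U_t,U_x\rangle_\fh=-2\int a_1a_2\,d\nu\,,\label{dens}\\
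\fs&:=\|U_t\|_\fh^2+\|U_x\|_\fh^2-e=\int(a_1^2+a_2^2-a_3^2)\,d\nu-\tfrac14(1-u^2)^3\,.\notag
\end{align}
For a linear wave, with state $\ba_L$, the terms $\frac14(1-u^2)^3$ are absent. Below, $\cT:=\{|\tau|>|\xi|\}$ is the set of timelike frequencies.

\begin{lemma}\label{L.linear}
\textup{(i)} The map $U_L\mapsto\widehat{u_L}$ is, up to a constant factor, an isometry from the space of linear waves onto the $L^2$ space on~$\cT$ with weight $|\tau|/\varrho(\sqrt{\tau^2-\xi^2})$. In particular $\|u_L\|_{L^2(\RR^2)}^2\lesssim E_L(U_L)$. As $t\to\infty$, the energy of $U_L(t)$ over a unit $x$-interval tends to zero, uniformly in the interval.

\textup{(ii)} Suppose that $Z$ has bounded linear energy on $[T,T']$ and solves~\eqref{bulk} with right hand side~$F$ and boundary condition $c_\al y^{1-2\al}\pd_yZ=2(Z-f)$. On this time interval,
\[
\|Z|_{y=0}\|_{L^2_{t,x}}\lesssim E_L(Z(T))^{1/2}+\|F\|_{L^1_tL^2_\al}+\|f\|_{L^2_{t,x}}\,.
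\]
If $F$ and the data vanish, then $\|e^{-\ep t}Z|_{y=0}\|_{L^2}\lesssim\ep^{-2\al}\|e^{-\ep t}f\|_{L^2}$ for all $\ep>0$.
\end{lemma}

\begin{proof}
The waves $a=\int\phi(\xi,\eta)e^{i(\tau t+\xi x)}d\xi$, with $\tau=\pm\sqrt{\xi^2+\eta^2}$ and $\phi\in C_0^\infty(\RR\times\RR_+)$, span a dense set. For them the local decay follows from stationary phase. Since $d\nu=\varrho\,\eta^{-2}|\tau\,d\tau|$, up to constants we have $\widehat{u_L}=\phi\,\varrho\,\eta^{-2}|\tau|$ and $E_L=\iint\tau^2\eta^{-2}|\phi|^2d\xi\,d\nu$. This gives the isometry, and the $L^2$ bound holds because $\varrho(\eta)\lesssim\eta\leq|\tau|$.

By (i) and Duhamel's formula, in (ii) we may assume that $F$ and the data vanish. Extend $f$ by zero and take the Laplace--Fourier transform of $(\Box+\eta^2)a=\eta^2f$. By~\eqref{KL}, the trace is obtained from~$f$ through the multiplier $2/(2+\zeta^\al)$, where $\zeta=\xi^2+(\ep+i\tau)^2$. Both estimates follow, because $|\zeta|\geq\ep^2$ and, as $\al<1$,
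\begin{equation}\label{sector}
|2+\zeta^\al|\gtrsim1+|\zeta|^\al\qquad\text{for }|\arg\zeta|<\pi\,.\qedhere
\end{equation}
\end{proof}

\begin{proposition}\label{P.gwp}
Each datum of finite energy generates a unique global solution. It satisfies $\ba\in C(\RR,\HH)$ and
\begin{equation}\label{cons}
\pd_te+\pd_x\fp=0\,,\qquad \pd_t\fp+\pd_x\fs=0\,.
\end{equation}
Moreover, also with $p$ and $q$ exchanged,
\begin{equation}\label{null}
\|w\|_{L^\infty_pL^2_q}\lesssim1\,,\qquad \|\De_zu\|_{L^\infty_pL^2_q}\lesssim\jb z^{1/2}\,.
\end{equation}
\end{proposition}

\begin{proof}
The Galerkin approximations for $U-U(0)$ conserve the energy, and their traces are locally precompact by Lemma~\ref{L.holder}. So a subsequence converges weakly to a solution whose energy never exceeds the initial one. As traces are bounded, uniqueness follows from the last estimate of Lemma~\ref{L.linear} with $\ep$ large. Restarting from any other time shows that $E$ is constant, which upgrades weak continuity in time to strong continuity.

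Mollify the equation in $(t,x)$ at scale~$\ep$ and test it against $\vp\,\pd U^\ep$, where $\vp\in C_0^\infty(\RR^2)$ and $\pd$ is $\pd_t$ or $\pd_x$. This gives~\eqref{cons} for $U^\ep$ up to the error
\[
\iint\vp\,\pd u^\ep\,\big[(W'(u))^\ep-W'(u^\ep)\big]\,dz\,,
\]
which is $O(\ep^{2\al-1})$ by~\eqref{Du}. Finally, $e\mp\fp\geq W(u)$ and
\[
\frac d{dt}\int\vp(t\mp x)\,e\,dx=\int\vp'(t\mp x)(e\mp\fp)\,dx\,.
\]
Letting $\vp$ tend to a step function we get the first bound in~\eqref{null}. The second follows from~\eqref{chain}.
\end{proof}

The laws~\eqref{cons} hold for linear waves too. Since $|\fp|\leq e$, energy travels at speed at most one. The momentum $P:=\int\fp\,dx$ is conserved, and so is $E_v:=\gamma_v(E-vP)$, the energy in the frame of velocity~$v$. The following facts about kinks are essentially known~\cite{CS}; we include the short proof.

\begin{proposition}\label{P.kink}
\textup{(i)} A bounded solution of $(-\pd_{xx})^\al\phi+W'(\phi)=0$ whose limits at $\pm\infty$ lie in $\{\pm1\}$ is $\pm1$ or a translate of $\pm K$.

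\textup{(ii)} If $U$ is a charged solution, then $E_v(U)\geq M$, with equality exactly when $U$ is a kink of velocity~$v$. In that case $E(U)=\gamma_vM$.
\end{proposition}

\begin{proof}
Bounded solutions are $C^2$ by~\cite[Lemma 2.1]{CS}. Assume that $\phi(+\infty)=1$ and slide $K_s:=K(\cdot-s)$. If $K_s-\phi$ is positive somewhere, it has a maximum point~$x_s$, at which $W'(K_s)\leq W'(\phi)$. Hence $[\phi(x_s),K_s(x_s)]$ meets $\{W''\leq0\}$, which forces $s-C\leq x_s\leq C$. Therefore $K_s\leq\phi$ for large~$s$. If there is a smallest such~$s$, say~$s_*$, the points $x_s$ with $s\uparrow s_*$ accumulate at a contact point, and $\phi=K_{s_*}$ by the strong maximum principle. If not, $\phi\geq1$, and the equation at a maximum point shows that $\phi\equiv1$.

Next, minimize the static energy among charged functions. Along a minimizing sequence, $\{w\geq\frac12\}$ is covered by a bounded number of unit intervals. After passing to a subsequence, these form groups of bounded diameter that move apart, and the sign changes across one of the groups. Centering there and taking a weak limit we find a charged minimizer. By~(i), the minimizers are the translates of $\pm\cK$. Now (ii) follows by rescaling $x$ in
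\[
E-vP=\tfrac12\|U_t+vU_x\|_{L^2_\al}^2+\tfrac{1-v^2}2\|U_x\|_{L^2_\al}^2+\tfrac12\|U_y\|_{L^2_\al}^2+\int W(u)\,dx\,,
\]
and noting that $P=vE$ for a traveling wave, by~\eqref{cons}.
\end{proof}

\section{Radiation and profiles}\label{S.rad}

In this section we split a solution into a part that escapes into the bulk and a part that is a convolution of~$h$, and show that the latter concentrates near finitely many points. The outcome is analogous to Tao's decomposition for Schr\"odinger equations in high dimensions~\cite{Tao}. We begin with the fact that only a finite amount of energy can be emitted.

\begin{lemma}\label{L.flux}
The restriction of $\widehat h$ to $\cT$ is a function, and
\[
\iint_\cT|\tau|\,\varrho\big(\sqrt{\tau^2-\xi^2}\big)\,|\widehat h|^2\,d\tau\,d\xi\lesssim1\,.
\]
\end{lemma}

\begin{proof}
Take a linear wave with $\widehat{u_L}\in C_0^\infty(\cT)$. By~\eqref{modes},
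\[
\frac d{dt}\Big(\langle\ba,\ba_L\rangle_\HH+\int h\,u_L\,dx\Big)=\int h\,\pd_tu_L\,dx\,.
\]
As $u_L$ is a Schwartz function, $|\iint h\,\pd_tu_L\,dz|\lesssim\|\ba_L\|_\HH$. The claim follows from Lemma~\ref{L.linear}(i) by duality.
\end{proof}

Fix $\chi\in C_0^\infty((\frac14,16))$ equal to~$1$ on $[\frac12,8]$. For $\mu\in2^{\mathbb Z}$ and $\mu\leq\eta<2\mu$, consider the multipliers
\[
\chi_\mu:=\chi\Big(\frac{\tau^2-\xi^2}{\mu^2}\Big)\,,\qquad \beta_\eta:=\frac{\eta^2(1-\chi_\mu)}{\eta^2+\xi^2-\tau^2}\,.
\]
As a function of $s=(\xi^2-\tau^2)/\eta^2$, $\beta_\eta$ equals~$1$ at $s=0$ and satisfies $|\pd_s^k\beta_\eta|\leq C_k\jb s^{-1-k}$ uniformly in~$\eta$. By~\eqref{modes}, $a=\chi_\mu a+\beta_\eta h$. The second term defines the \emph{bound field}
\[
\bB[h]:=\big(\eta^{-1}\pd_t\beta_\eta h,\ \eta^{-1}\pd_x\beta_\eta h,\ (\beta_\eta-1)h\big)\,.
\]
Its symbol vanishes at the origin and $h$ is bounded, so $\bB[h]$ is the sum of its Littlewood--Paley pieces $\bB_\la[h]$, localized to $|(\tau,\xi)|\asymp\la\in2^{\mathbb Z}$. For fixed~$\eta$, each piece is the convolution of~$h$ with a Schwartz function of mean zero.

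\begin{lemma}\label{L.bound}
One has $\|\bB_\la[h](\cdot,\eta)\|_{L^\infty_tL^2_x}\lesssim\Theta(\la,\eta)$, where $\Theta$ does not depend on the solution and $\sum_\la\Theta(\la,\cdot)\in L^2(d\nu)$.
\end{lemma}

\begin{proof}
Put $\varpi(\la):=\min(\la^{-\al},\la^{-1/2})$. We claim that one can take
\[
\Theta:=\la\eta^{-1}\varpi(\la)\quad\text{if }\la\leq\eta\,,\qquad \Theta:=\jb\la^{1/2}\varpi(\la)\quad\text{if }\la>\eta\,.
\]
Since $\al>\frac12$, this gives $\sum_\la\Theta\lesssim1+\eta^{-1/2}\in L^2(d\nu)$.

By~\eqref{Du}, the piece of~$h$ at frequency~$\la$ is $O(\varpi(\la))$ in $L^\infty_tL^2_x$. This settles the case $\la\leq\eta$, where the symbol has size $\la/\eta$ and is smooth at scale~$\la$. It also takes care of the term $-h$ when $\la>\eta$.

For the remaining terms, split $\beta_\eta$ dyadically into pieces of size $2^{-k}$ supported in $|s|\lesssim2^k$, with $k\geq0$. Only those with $\ell:=2^k\eta^2/\la\lesssim\la$ contribute. In terms of the variables dual to $(p,q)$ we have $\tau^2-\xi^2=4\xi_p\xi_q$. After an angular partition of unity we may thus assume, by symmetry, that $|\xi_p|\asymp\la$ and $|\xi_q|\lesssim\ell$. The corresponding term has the form
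\[
2^{-k}\frac\la\eta\int\la\,\psi(\la s)\,\sk*\De^p_sh\;ds\,,\qquad|\sk(p,q)|\lesssim\la\ell\,\jb{\la p}^{-2}\jb{\ell q}^{-2}\,,
\]
with $\psi$ a fixed Schwartz function. By~\eqref{Dh}, the Cauchy--Schwarz inequality and~\eqref{null},
\[
|\sk*\De^p_sh|^2\lesssim\big(|\sk|*(w+|\De^p_su|)^2\big)\big(|\sk|*|\De^p_su|^2\big)\lesssim\ell\jb s\,|\sk|*|\De^p_su|^2\,.
\]
Integrating in $x$ and using~\eqref{Du}, we bound the norm of this term by a multiple of
\[
2^{-k}\la\eta^{-1}\big(\ell\jb{1/\la}\big)^{1/2}\varpi(\la)=2^{-k/2}\jb\la^{1/2}\varpi(\la)\,,
\]
which can be summed in~$k$.
\end{proof}

\begin{proposition}\label{P.scatter}
For every solution there is a linear wave $U_L$ such that
\[
\|\ba(t)-\bB[h](t)-\ba_L(t)\|_\HH\to0\qquad\text{as }t\to+\infty\,.
\]
\end{proposition}

\begin{proof}
The difference $\ba-\bB[h]$ is bounded in~$\HH$. It is the linear state vector of $\chi_\mu a$, which solves $(\Box+\eta^2)\chi_\mu a=\eta^2h_\mu$ with $h_\mu:=\chi_\mu h$. Let $\omega:=\sqrt{\xi^2+\eta^2}$ and denote by a tilde the Fourier transform in~$x$. By Duhamel's formula it suffices to show that
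\[
\sum_\mu\int_\RR\int_\mu^{2\mu}\Big|\int_{t_1}^{t_2}e^{\pm i\omega t}\,\widetilde h_\mu(t,\xi)\,dt\Big|^2\eta^2\,d\nu\,d\xi\to0\qquad\text{as }t_1,t_2\to\infty\,.
\]
Since $\eta^2d\nu=\varrho\,\omega\,d\omega$, Plancherel's theorem in~$\omega$ bounds this by a multiple of
\[
\int_{t_1}^{t_2}\sum_\mu\varrho(\mu)\int(|\xi|+\mu)\,|\widetilde h_\mu(t,\xi)|^2\,d\xi\,dt\,.
\]
The last integral, taken over all times, is finite by Lemma~\ref{L.flux}.
\end{proof}

We say that a solution is \emph{nonradiative} if $\ba=\bB[h]$ at all times. This notion is invariant under translations and time reversal. For such a solution $\chi_\mu a=0$, so $h_\mu=0$ for all~$\mu$ and $a=\beta_\eta h$. In view of~\eqref{KL},
\begin{equation}\label{spec}
\widehat u=\widehat h=0\ \text{ on }\cT\,,\qquad \widehat u=g\,\widehat h\ \text{ on }\{|\tau|\neq|\xi|\}\,,\qquad g:=\frac2{2+|\xi^2-\tau^2|^\al}\,.
\end{equation}

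\begin{lemma}\label{L.decay}
Let $\te:=\kappa/8$. There is $\delta_0\in(0,\frac12)$, depending only on $\al$ and the energy bound, with the following property. Define the \emph{core} of a solution as $\cC:=\{w>\delta_0\}\subset\RR^2$. If the solution is nonradiative, then
\[
w(z)\lesssim\jb{\dist(z,\cC)}^{-1-\te}\,.
\]
In particular, a nonradiative solution with empty core is a vacuum.
\end{lemma}

\begin{proof}
Let $P_\la$ and $Q_\mu$ be Littlewood--Paley projections in $p$ and~$q$. The kernels of $gP_\la Q_\mu$ and $(g-1)P_\la Q_\mu$ are, respectively, $\min(1,(\la\mu)^{-\al})$ and $\min(1,(\la\mu)^{\al})$ times a function $\la\mu\,\sk(\la p,\mu q)$. Here $\sk$ ranges over a bounded set of Schwartz functions with mean zero in each variable.

We first show that
\begin{equation}\label{L1}
\|\De^p_sh\|_{L^\infty_pL^1_q}\lesssim|s|^{1/2}+|s|\,.
\end{equation}
By~\eqref{Dh} and~\eqref{null}, the left hand side is $\lesssim\jb s^{1/2}\|\De_s^pu\|_{L^\infty_pL^2_q}\lesssim\jb s$. So $\|P_\la h\|_{L^\infty_pL^1_q}\lesssim1$ for $\la\geq1$, and~\eqref{spec} and Young's inequality give
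\[
\|P_\la u\|_{L^\infty_pL^2_q}\lesssim\sum_\mu\min(1,(\la\mu)^{-\al})\,\mu^{1/2}\lesssim\la^{-1/2}\,.
\]
For $\la<1$ the same bound follows from~\eqref{null}. Therefore $\|\De^p_su\|_{L^\infty_pL^2_q}\lesssim\sum_\la\min(1,\la|s|)\la^{-1/2}\lesssim|s|^{1/2}$, which proves~\eqref{L1}.

The function $u-h$ is H\"older continuous and uniformly square integrable on null lines. Hence the square partial sums of $\sum P_\la Q_\mu(u-h)$ converge to it uniformly. As $P_\la Q_\mu(u-h)=(g-1)P_\la Q_\mu h$, adding up the kernel bounds we obtain
\begin{equation}\label{hyper}
|u-h|(z)\lesssim\iint\min\big(|sr|^{-1-\te},|sr|^{-1-\al}\big)\,|\De^p_s\De^q_rh(z)|\,ds\,dr\,.
\end{equation}

Measure distances with the norm $\max(|p|,|q|)$. For $D\geq1$, let $\ep(D)\leq\delta_0$ be the supremum of~$w$ at distance at least~$D$ from~$\cC$, and take $z$ at distance at least~$2D$. On the square of radius~$D$ about~$z$, $u$ stays within $\ep(D)$ of one vacuum. There the increments of~$h$ with step~$s$ are
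\begin{equation}\label{incr}
\lesssim\ep(D)\min(\ep(D),|s|^\kappa)\leq\ep(D)^{3/2}\min(1,|s|)^{\kappa/2}\,.
\end{equation}
Taking the geometric mean of the bounds in $s$ and~$r$, we see that the region $|s|,|r|\leq D$ contributes $O(\ep(D)^{3/2})$ to~\eqref{hyper}.

Elsewhere we may assume by symmetry that $|r|\geq\max(D,|s|)$, and we use
\[
|\De^p_s\De^q_rh(p,q)|\leq|\De^p_sh(p,q)|+|\De^p_sh(p,q+r)|\,.
\]
The first term contributes $O(\ep(D)^{3/2})$ for $|s|\leq D$, by~\eqref{incr}, and $O(D^{-2\al})$ for $|s|\geq D$. By~\eqref{L1}, the second contributes at most a multiple of
\[
D^{-1-\te}\int_0^1s^{-\frac12-\te}\,ds+\int_1^\infty s^{-\al}\max(D,s)^{-1-\al}\,ds\lesssim D^{-1-\te}+D^{-2\al}\,.
\]
Since $|u-h|=\frac12|u|w$ and $2\al>1+\te$, we conclude that
\[
\ep(2D)\leq C\ep(D)^{3/2}+CD^{-1-\te}\,,
\]
with $C$ independent of~$\delta_0$. Choosing $C\delta_0^{1/2}\leq\frac14$ and iterating gives the estimate. If $\cC$ is empty, then $u\equiv\pm1$ and $\ba=\bB[h]=0$.
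\end{proof}

By H\"older continuity there is $\ep_0>0$ such that $\int_{x-1}^{x+1}W(u(t,x'))\,dx'\geq\ep_0$ whenever $(t,x)\in\cC$. Finite speed of propagation then gives, for any solution and all~$s$,
\begin{equation}\label{speed}
(t,x)\in\cC\quad\Longrightarrow\quad\int_{|x'-x|\leq|t-s|+1}e(s,x')\,dx'\geq\ep_0\,.
\end{equation}
So the core lies in a set of the form $\{|x|\leq|t|+R\}$, and nonradiative solutions other than the vacua have energy at least~$\ep_0$.

\begin{proposition}\label{P.prof}
Let $U$ be a solution and $t_n\to+\infty$. If $U$ is nonradiative, so that $U_L=0$, the sequence $t_n$ may be arbitrary. After passing to a subsequence, there are $J\geq0$ centers $x_n^1<\dots<x_n^J$ with $x_n^{j+1}-x_n^j\to\infty$ and nonvacuum, nonradiative solutions $U^j$, called the \emph{profiles}, such that:
\begin{enumerate}
\item[(a)] $u(t_n+t,x_n^j+x)\to u^j(t,x)$ locally uniformly. For bounded~$t$, $w(t_n+t,x)\to0$ as $n$ and $\min_j|x-x_n^j|$ tend to infinity.
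\item[(b)] For each $t$,
\[
\ba(t_n+t)=\ba_L(t_n+t)+\sum_j\ba^j(t,\cdot-x_n^j)+o(1)\quad\text{in }\HH\,.
\]
The densities $e,\fp,\fs$ split in the same way in $L^1(\RR)$.
\item[(c)] If $U$ is nonradiative, then $w(t_n,x)\leq C\sum_j\jb{x-x_n^j}^{-1-\te}$ with $C$ independent of~$n$.
\end{enumerate}
\end{proposition}

\begin{proof}
For any $x_n$, a subsequence of the translates of~$u$ by $(t_n,x_n)$ converges locally uniformly, say to~$u_*$. The translates of $\ba_L$ tend weakly to zero by Lemma~\ref{L.linear}. By Lemma~\ref{L.bound} and Proposition~\ref{P.scatter}, those of~$\ba$ then converge weakly to $\bB[H(u_*)]$ at each time. Passing to the limit in~\eqref{modes} we obtain a nonradiative solution, with no more energy than~$U$.

If this limit is not a vacuum it has a core, and by~\eqref{speed} the energy of $U(t_n)$ at bounded distance from~$x_n$ is at least~$\ep_0$. So there can be at most $E/\ep_0$ mutually diverging sequences with nonvacuum limits. Choosing the subsequence so that their number is maximal gives~(a).

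Far from the centers $w$ is small, and $|\De_zh|\lesssim w^2+w(\cdot+z)^2$ for fixed~$z$. Since $w$ is bounded in $L^2_x$, it follows that
\begin{equation}\label{hsplit}
\De_zh(t_n+t)-\sum_j\De_zh^j(t,\cdot-x_n^j)\to0\quad\text{in }L^2(\RR)\,.
\end{equation}
Likewise, $(1-u^2)^3$ splits in~$L^1$. If $\sk$ is a Schwartz function of mean zero, then $\sk*h=\int\sk(-z)\De_zh\,dz$. By~\eqref{Du} and dominated convergence, \eqref{hsplit} thus holds with $\bB_\la[\,\cdot\,]$ in place of $\De_z$, for each $\la$ and~$\eta$. Lemma~\ref{L.bound} allows us to sum in~$\la$ and integrate in~$\eta$, which proves the first part of~(b). The cross terms in~\eqref{dens} tend to zero in~$L^1$, because the centers diverge and $\ba_L$ decays locally.

If $U$ is nonradiative, (b) provides $R$ such that, for large~$n$, the energy of $U(t_n)$ at distance more than~$R$ from the centers is less than~$\ep_0$. By~\eqref{speed}, $\dist((t_n,x),\cC)\geq\min_j|x-x_n^j|-R-1$, and (c) follows from Lemma~\ref{L.decay}.
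\end{proof}

When we speak of the profiles along a sequence of times, it is understood that we have passed to such a subsequence.

\section{Rigidity of nonradiative solutions}\label{S.rigid}

Let us call a nonradiative solution \emph{expanding} if, along any sequence with $|t_n|\to\infty$, it has $J\geq2$ profiles and $\liminf(x_n^J-x_n^1)/|t_n|>0$. The goal of this section is the following trichotomy. We do not know whether expanding solutions exist, but it will turn out that they never occur as late time limits.

\begin{thm}\label{T.rigid}
A nonradiative solution is a vacuum, a kink, or a charged expanding solution.
\end{thm}

We start with a Carleman estimate for functions with a spectral gap. What matters is that the constant in the second inequality does not depend on the weight.

\begin{lemma}\label{L.carleman}
Let $\tau>0$, let $F\in L^2(\RR)$ satisfy $\widehat F=0$ on $(-\tau,\tau)$, and set $\widehat\Psi:=g(\tau,\cdot)\widehat F$. For all integers $k\geq0$,
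\[
\|x^k\Psi\|_{L^2}\leq C_k\|x^kF\|_{L^2}\,,\qquad \|x^k\Psi\|_{L^2}\leq C\|x^{k+1}F\|_{L^2}\,.
\]
The constants do not depend on~$\tau$, and $C$ does not depend on~$k$.
\end{lemma}

\begin{proof}
We work on $\xi>\tau$, the other half-line being analogous. There $g$ is the restriction of
\[
G(\zeta):=\frac2{2+(\zeta-\tau)^\al(\zeta+\tau)^\al}\,,
\]
which is holomorphic in $\Real\zeta>\tau$. In this half-plane $|\zeta+\tau|\geq|\zeta-\tau|$, so~\eqref{sector} and $2\al>1$ imply $|G(\zeta)|\lesssim\min(1,|\zeta-\tau|^{-1})$.

By Cauchy's estimates, $|G^{(j)}(\xi)|\leq C_j(\xi-\tau)^{-j}$. If $\widehat F\in H^k$, its derivatives of order less than~$k$ vanish at~$\tau$, and so do those of $G\widehat F$. The first estimate then follows from Leibniz's rule and Hardy's inequality.

For the second, insert $\widehat F(\xi)=\frac1{k!}\int_\tau^\xi(\xi-\xi')^k\widehat F^{(k+1)}(\xi')\,d\xi'$ and differentiate to get
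\[
\widehat\Psi^{(k)}(\xi)=\int_\tau^\xi\sk(\xi,\xi')\,\widehat F^{(k+1)}(\xi')\,d\xi'\,,
\]
where
\[
\sk(\xi,\xi')=\frac1{k!}\,\pd_\xi^k\big[G(\xi)(\xi-\xi')^k\big]=\frac1{2\pi i}\oint\Big(\frac{\zeta-\xi'}{\zeta-\xi}\Big)^k\frac{G(\zeta)}{\zeta-\xi}\,d\zeta\,.
\]
The integrand is $O(|\zeta|^{-2})$, so the contour about~$\xi$ can be opened into the line $\Real\zeta=\frac12(\tau+\xi)$. On this line $|\zeta-\xi'|\leq|\zeta-\xi|=|\zeta-\tau|$. Therefore $|\sk|\lesssim(\xi-\tau)^{-1}$ uniformly in~$k$, and Hardy's inequality concludes the proof.
\end{proof}

We use this estimate as in the proofs of absence of embedded eigenvalues~\cite{FH}.

\begin{proposition}\label{P.strip}
A nonvacuum, nonradiative solution whose core lies in a strip $\{|x-vt|\leq R\}$, with $v\in\RR$, is a kink.
\end{proposition}

\begin{proof}
Along any sequence of times there is a profile, since $E>0$. As profiles have cores, there is only one, and it can be centered at~$vt_n$. In particular $\cC$ is unbounded, so $|v|\leq1$. Moreover $|v|\neq1$, because $w^2$ is uniformly continuous and, by~\eqref{null}, integrable over null strips.

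Compose $u$ with the Lorentz transformation that brings the strip to rest. Let $\Omega$ be the closure, in the locally uniform topology, of the time translates of the resulting function. It is a compact metric space. Each $f\in\Omega$ satisfies~\eqref{spec} and, by Lemma~\ref{L.decay}, $|1-f^2|\leq C\jb x^{-1-\te}$. By the Krylov--Bogolyubov theorem, $\Omega$ carries a probability measure invariant under time translations. Fix $s\in\RR$ and define two elements of $L^2(\Omega\times\RR)$ by
\[
\Psi(f,x):=f(s,x)-f(0,x)\,,\qquad F(f,x):=H(f(s,x))-H(f(0,x))\,.
\]
Since $H'(\pm1)=0$, they satisfy
\begin{equation}\label{FV}
|F|\leq C\jb x^{-1-\te}|\Psi|\,.
\end{equation}

By the spectral theorem, we can identify $L^2(\Omega)$ with a space $L^2(d\vartheta)$ on which time translations act as multiplication by $e^{it\tau(\vartheta)}$. Both $\Psi$ and~$F$ contain the factor $e^{is\tau(\vartheta)}-1$, so they vanish where $\tau(\vartheta)=0$. Testing~\eqref{spec} against a countable dense set of functions shows that, for almost every other~$\vartheta$, the pair $\Psi(\vartheta,\cdot)$, $F(\vartheta,\cdot)$ is as in Lemma~\ref{L.carleman}, with gap $|\tau(\vartheta)|$. Hence both estimates of that lemma hold in $L^2(\Omega\times\RR)$.

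The first estimate and~\eqref{FV} show inductively that $\|x^k\Psi\|<\infty$ for all~$k$. The second gives
\[
\|x^k\Psi\|\leq C\|x^k\jb x^{-\te}\Psi\|\leq\tfrac12\|x^k\Psi\|+CR_1^k\|\Psi\|
\]
with $R_1$ independent of~$k$. Letting $k\to\infty$, we find that $\Psi$ is supported in $|x|\leq R_1$. Then $\widehat\Psi(\vartheta,\cdot)$ is an entire function that vanishes on an interval, so $\Psi=0$. Applying this to all rational~$s$, we deduce that $\Omega$ contains a function $\phi(x)$ independent of time.

Thus some profile $U^1$ of $U$ has trace $\phi(\gamma_v(x-vt))$. By~\eqref{spec}, $(-\pd_{xx})^\al\phi+W'(\phi)$ is a polynomial, which must be zero because $\phi$ tends to vacua at infinity. By Proposition~\ref{P.kink}(i), $U^1$ has the same trace as a kink of velocity~$v$. Their difference is a linear wave with zero trace, so it vanishes by Lemma~\ref{L.linear}. Consequently $U$ is charged and, by Proposition~\ref{P.prof}(b), $E_v(U)=E_v(U^1)=M$. Proposition~\ref{P.kink}(ii) shows that $U$ is a kink.
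\end{proof}

It remains to control the shape of the core. This is done with moment conditions like those that describe the range of the Radon transform~\cite{Helgason}.

\begin{proof}[Proof of Theorem~\ref{T.rigid}]
Changing the sign of $U$ if necessary, assume that $u(t,+\infty)=1$. Set $\rho:=1-h$ in the neutral case and $\rho:=\sgn x-h$ in the charged case. In both cases $\widehat\rho=0$ on~$\cT$. Since $\cC\subset\{|x|\leq|t|+R\}$, Lemma~\ref{L.decay} and~\eqref{Dh} give $\int\jb x^k|\rho|\,dx\leq C\jb t^{k+1}$ for $k=0,1$. We claim that
\[
m_k(t):=\int x^k\rho(t,x)\,dx\,,\qquad k=0,1\,,
\]
is a polynomial of degree at most $k+1$. Indeed, if $\widehat\vp\in C_0^\infty(\RR\setminus\{0\})$, $\widehat\psi\in C_0^\infty(\RR)$ and $\psi(0)=1$, the function $\vp(t)x^k\psi(\ep x)$ has its spectrum in~$\cT$ for small~$\ep$. Pairing it with~$\rho$ and letting $\ep\to0$ shows that $\widehat m_k$ is supported at the origin.

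Along any sequence of times, Proposition~\ref{P.prof}(c) gives
\begin{equation}\label{step}
|h(t_n,x)-S_n(x)|\leq C\sum_j\jb{x-x_n^j}^{-2-2\te}\,,
\end{equation}
where $S_n$ takes the values $\pm1$ and jumps exactly at the centers of the charged profiles.

\smallskip\noindent\emph{Neutral solutions.} Suppose that there are neutral, nonvacuum, nonradiative solutions below our energy bound. Take one whose energy exceeds the infimum by less than~$\ep_0$. As $1-h=\frac12(1-u)^2(2+u)\geq-Cw^2$, the affine function $m_0$ is bounded below, hence constant.

If $J\geq2$ along some sequence, every profile has energy at most $E-\ep_0$ and is therefore charged. Then $S_n=-1$ on $(x_n^1,x_n^2)$, and~\eqref{step} gives $m_0(t_n)\to\infty$, which is absurd. So $J=1$ along every sequence. It follows that $f:=u-1$ is bounded in $L^\infty_tL^1_x$, and that the core meets every time slab of a certain fixed length. In particular,
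\begin{equation}\label{mass}
\liminf_{T\to\infty}\frac1T\int_0^T\!\!\int f^2\,dx\,dt>0\,.
\end{equation}

We now show that $m_0>0$. Let $\Xi_n$ be the square partial sums of $\sum P_\la Q_\mu$, taken with real, even symbols. Then $\Xi_n^2(h-u)\to h-u$ uniformly. By~\eqref{spec}, $\Xi_n^2(h-u)=\sk*\sk*f$, where $\sk$ is the real, even Schwartz kernel of $2^{-1/2}|\xi^2-\tau^2|^{\al/2}\,\Xi_n$. For fixed~$n$,
\[
\int_0^T\!\!\int f\,(\sk*\sk*f)\,dx\,dt=\int_0^T\!\!\int(\sk*f)^2\,dx\,dt+O(1)\,.
\]
Hence $\liminf T^{-1}\int_0^T\!\int f\,(h-u)\,dx\,dt\geq0$. On the other hand, $\rho=\frac12f^2(3+f)$ and $h-u=-\rho-f$, so
\[
f\,(h-u)=3\rho-f^2-\tfrac12f^2(3+f)^2\leq3\rho-f^2\,.
\]
Together with~\eqref{mass}, this gives $m_0>0$.

By~\eqref{step}, $m_1(t_n)=m_0x_n^1+O(1)$ along every sequence. Since $|x_n^1|\leq|t_n|+O(1)$, the polynomial $m_1$ is affine, and the core stays at bounded distance from the line $x=m_1(t)/m_0$. By Proposition~\ref{P.strip}, $U$ is a kink, contrary to its being neutral. We conclude that the only neutral nonradiative solutions are the vacua, so \emph{all profiles are charged}.

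\smallskip\noindent\emph{Charged solutions.} Let $X:=m_0/2$, which is affine, and
\[
Y(t):=m_1-X^2=\int(x-X)\big(\sgn(x-X)-h\big)\,dx\,,
\]
which is a polynomial of degree at most two. Along a sequence of times, $J$ is odd and $X(t_n)=\sum_j(-1)^{j+1}x_n^j+O(1)$ by~\eqref{step}. Hence
\[
L_n:=\max_j|x_n^j-X(t_n)|\leq x_n^J-x_n^1+O(1)\,.
\]
Because $|S_n|=1$, \eqref{step} also gives, with $X=X(t_n)$,
\begin{equation}\label{Y}
Y(t_n)=\int|x-X|\,|\sgn(x-X)-S_n|\,dx+O(1+L_n)\,.
\end{equation}
In particular $Y(t_n)=O(1+L_n^2)$, which is bounded if $J=1$. If $J\geq3$, then $L_n\to\infty$. Let $\ell_n\to\infty$ be the smallest distance between centers. On one side of the center farthest from~$X$, $S_n$ differs from $\sgn(x-X)$ on an interval of length $\min(\ell_n,L_n/2)$. The integral in~\eqref{Y} is thus at least $L_n\min(\ell_n,L_n/2)$, and $Y(t_n)\to+\infty$.

It follows that $Y$ is bounded below, so it is either constant or of order~$t^2$. In the first case $J=1$ and $x_n^1=X(t_n)+O(1)$ along every sequence. The core then lies in a strip, and $U$ is a kink by Proposition~\ref{P.strip}. In the second case $\liminf L_n/|t_n|>0$ whenever $|t_n|\to\infty$, so $U$ is expanding.
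\end{proof}

\section{Resolution into kinks}\label{S.res}

We will first obtain the resolution along one sequence of times, and then propagate it with an almost monotone quantity. Both steps use the same identity. For a smooth convex function~$b$ with $b''$ compactly supported, let
\[
I_b[U](t):=\int\big[(b(v)-vb'(v))\,e+b'(v)\,\fp\big]_{v=x/t}\,dx\,,\qquad t\geq1\,.
\]
This function is bounded, and by~\eqref{cons}
\begin{equation}\label{Mor}
\frac d{dt}I_b[U]=\frac1t\int b''(x/t)\,\Pi_{x/t}\,dx\,,\qquad \Pi_v:=v^2e-2v\fp+\fs\,.
\end{equation}
The same holds for linear waves. Selecting good times with such an identity is a familiar device; see~\cite{Graf,DJKM}.

\begin{proposition}\label{P.seq}
Given finitely many solutions, there is a sequence $t_n\to\infty$ along which every profile of each of them is a kink, whose velocity is $\lim x_n^j/t_n$.
\end{proposition}

\begin{proof}
Take $b''=1$ on $[-2,2]$, and let $I$ be the sum of $I_b[U]-I_b[U_L]$ over the given solutions. Let $t_n$ maximize $I(t)-\frac1n\log t$ on $[n,\infty)$. Then
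\[
t_n\big(I(t_n+T)-I(t_n)\big)\leq T/n\qquad\text{for all }T>0\,.
\]
Let $U^j$ run over all the profiles along~$t_n$. We may assume that $x_n^j/t_n\to v^j\in[-1,1]$. By~\eqref{Mor}, Proposition~\ref{P.prof}(b) and dominated convergence,
\begin{equation}\label{press}
\sum_j\int_0^T\!\!\int\Pi_{v^j}[U^j]\,dx\,dt\leq0\qquad\text{for all }T>0\,.
\end{equation}

Take a nonnegative $\vp\in C_0^\infty(\RR)$ with $\vp(s)=s^2/2$ for $|s|\leq3$. For any solution and $|v|\leq1$, \eqref{cons} gives
\[
\frac{d^2}{dt^2}\int\vp\Big(\frac{x-vt}T\Big)e\,dx=\frac1{T^2}\int\vp''\Big(\frac{x-vt}T\Big)\Pi_v\,dx\,.
\]
As $T\to\infty$, the energy in $|x|>2T$ tends to zero uniformly in $0\leq t\leq T$. Integrating twice, we get
\[
\int\vp\Big(\frac xT-v\Big)e(T,x)\,dx=\frac1{T^2}\int_0^T(T-t)\int\Pi_v\,dx\,dt+o(1)\,.
\]
In view of~\eqref{press}, $\int\vp(x/T-v^j)\,e^j(T,x)\,dx\to0$ for each~$j$. So the centers of all the profiles of~$U^j$, as $T\to\infty$, are $v^jT+o(T)$. By Theorem~\ref{T.rigid}, $U^j$ is a kink, and its velocity is~$v^j$.
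\end{proof}

The next lemma is a monotonicity formula of the type introduced by Martel, Merle and Tsai~\cite{MMT}. Here it has to hold in the presence of large radiation and of algebraic tails.

\begin{lemma}\label{L.mono}
Let $U$ be a solution. There is $\delta_1>0$ with the following property. If $\supp b''$ is contained in an open set $O\subset(-1,1)$ and $w\leq\delta_1$ on $\{T\leq t\leq T',\ x/t\in O\}$, then
\[
I_b[U](T')\geq I_b[U](T)-o(1)\,,
\]
where $o(1)\to0$ as $T\to\infty$, uniformly in~$T'$. For a linear wave and such a function~$b$, $I_b[U_L](t)$ has a limit as $t\to\infty$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $b$ and~$O$. Since~\eqref{Mor} is linear in~$b''$, we may assume that $O$ is an interval. Then $|u-\si|\leq\delta_1$ in the region considered, for some $\si\in\{\pm1\}$.

We first estimate the trace. Take $\chi_1\in C_0^\infty(O)$ equal to~$1$ on $\supp b''$ and $\chi_2\in C_0^\infty([0,1))$ equal to~$1$ near~$0$, and put $Z:=\chi_1(x/t)\chi_2(y/t)(U-\si)$. Integrating from $y=0$ we find
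\[
\|U-\si\|^2_{L^2_\al(|x|,y<t)}\lesssim t^2\|U_y\|_{L^2_\al}^2+t^{3-2\al}\lesssim t^2\,.
\]
Hence Lemma~\ref{L.linear}(ii) applies to~$Z$, with $E_L(Z)\lesssim1$, $\|F(t)\|_{L^2_\al}\lesssim1/t$ and $f=\chi_1\cdot(h-\si)$. By~\eqref{Dh}, $|f|\leq C\delta_1|Z|$ on $y=0$ with $C$ independent of $b$ and~$O$, so this term can be absorbed if $\delta_1$ is small. The trace of~$Z$ is thus bounded in~$L^2$ over each dyadic subinterval of $[T,T']$, and
\begin{equation}\label{trace}
\int_T^{T'}\!\!\int_{x/t\in\supp b''}(u-\si)^2\,dx\,\frac{dt}t\lesssim\frac1T\,.
\end{equation}

Now let $c:=a-\si$, which solves $(\Box+\eta^2)c=\eta^2(h-\si)$. A computation shows that $\Pi_v=\int\Pi_v^\eta\,\eta^{-2}d\nu+O((u-\si)^2)$, with
\[
\Pi_v^\eta:=(c_t+vc_x)^2+(c_x+vc_t)^2-(1-v^2)\eta^2c^2\,.
\]
Dropping both squares, or changing the sign of the second one, gives respectively
\[
\frac{\Pi^\eta_v}{1-v^2}\geq-\eta^2c^2\,,\qquad \frac{\Pi^\eta_v}{1-v^2}\geq c_t^2-c_x^2-\eta^2c^2=\tfrac12\Box(c^2)-\eta^2c\,(h-\si)\,.
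\]
We combine these with weights $1-\chi_3(t\eta)$ and $\chi_3(t\eta)$, where $0\leq\chi_3\leq1$ is smooth, vanishes on $[0,1]$ and equals~$1$ on $[2,\infty)$. As $\int c\,d\nu=u-\si$,
\[
\Big|(h-\si)\int\chi_3c\,d\nu\Big|\lesssim(u-\si)^2+\int(1-\chi_3)\,c^2\,d\nu\,.
\]
In~\eqref{Mor}, $\eta^{-2}\Box(c^2)$ is multiplied by a function supported in $\{|x|<t,\ t\eta\geq1\}$ whose derivatives of order~$k$ are $O(t^{-1-k})$. Integrating by parts and using~\eqref{trace} and the energy bound, we arrive at
\[
I_b[U](T)-I_b[U](T')\lesssim\frac1T+\sup_{t\geq T}\big(\cR+\cR^{1/2}\big)(t)+\int_T^\infty\cR(t)\,\frac{dt}t\,,
\]
where
\[
\cR(t):=\int\min\big(1,(t\eta)^{-2}\big)\,\|c(t,\cdot,\eta)\|^2_{L^2(|x|<t)}\,d\nu\,.
\]

To estimate $\cR$, fix $\ep>0$ with $2\al(1-\ep)>1$, and note that
\[
t\int\min(1,(t\eta)^{-2})\,d\nu\lesssim t^{1-2\al}\,.
\]
Since $c=a_3+O(1)$, the range $\eta\geq t^{\ep-1}$ contributes $O(t^{-2\ep}+t^{1-2\al})$.

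For smaller~$\eta$, split $a$ into the free Klein--Gordon evolution $a^0$ of its data at time zero and a Duhamel term. As $h$ is bounded, the local energy inequality bounds the square of the $L^2(|x|<t)$ norm of the Duhamel term by $Ct^3\eta^2$. This contributes at most $Ct\,\nu([0,t^{\ep-1}])\lesssim t^{1-2\al(1-\ep)}$. With $E_\eta:=\|\ba(0,\cdot,\eta)\|_{L^2}^2$ and $L:=\max(t,1/\eta)$, the same inequality gives
\[
\int_{|x|<L}\big((a^0)^2+\eta^{-2}(\pd_xa^0)^2\big)\,dx\lesssim E_\eta+L\,.
\]
If $t\eta\leq1$, Sobolev's inequality then yields $(a^0)^2\lesssim\eta E_\eta+1$ for $|x|<L$. In either case $\|a^0\|^2_{L^2(|x|<t)}\lesssim\min(1,t\eta)E_\eta+t$. Altogether, for some $\ep'>0$,
\[
\cR(t)\lesssim t^{-\ep'}+\int\min\big(t\eta,(t\eta)^{-2}\big)E_\eta\,d\nu\,.
\]
Since $\int E_\eta\,d\nu<\infty$, $\cR$ tends to zero and is integrable with respect to $dt/t$. This proves the first assertion.

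For a linear wave the same computation applies with $h=\si=0$, and~\eqref{trace} follows from Lemma~\ref{L.linear}(i). So $I_b[U_L]$ is bounded and almost increasing, and hence converges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.main}]
Existence and uniqueness were shown in Proposition~\ref{P.gwp}. Let $t_n$ be the sequence that Proposition~\ref{P.seq} provides for~$U$, and let $v_1\leq\dots\leq v_N$ be the velocities of its kinks. Denote by $K_{\mathbf x}$ the multikink in~\eqref{res2} with positions $\mathbf x=(x_1<\dots<x_N)$, and set
\[
\bd(t):=\inf_{\mathbf x}\Big\{\|u(t)-K_{\mathbf x}\|_{L^\infty}+\sum_{j<N}\frac1{x_{j+1}-x_j}+\sum_j\Big|\frac{x_j}t-v_j\Big|\Big\}\,.
\]
This function is continuous and $\bd(t_n)\to0$. Fix a small $\delta>0$, and let $T_n\leq\infty$ be the first time after~$t_n$ at which $\bd=\delta$. While $\bd(t)\leq\delta$, the function $u(t)$ passes exactly $N$ times between $\{u\leq-\frac12\}$ and $\{u\geq\frac12\}$. Let $x_j(t)$ be its first zero in the $j$th transition. Every zero of $u(t)$ is at bounded distance from some $x_j(t)$, and $|x_j(t)/t-v_j|\leq2\delta$ for large~$t$.

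\smallskip\noindent\emph{Claim.} Along any sequence of finite times $s_n\in[t_n,T_n]$, the profiles are exactly $N$ kinks, with velocities $v_1,\dots,v_N$.
\smallskip

Let $U^i$ be these profiles. If $s_n-t_n$ is bounded, they are translates of the profiles along~$t_n$, so we may assume that $s_n-t_n\to\infty$. Each $U^i$ is charged, so its trace vanishes somewhere at time zero. Its center is therefore at bounded distance from some $x_j(s_n)$, and we put $v(i):=v_j$. In particular there are no profiles if $N=0$.

Let $N\geq1$. The function $-\gamma_{v_j}(1-v_jv)$ is the tangent at~$v_j$ of the strictly convex function $-\sqrt{1-v^2}$. The maximum of these tangents has its corners strictly between consecutive distinct velocities. Smoothing them, we get a convex function~$b$ that equals the $j$th tangent near~$v_j$ and has $\supp b''\subset(-1,1)$. If $\delta$ is small, Lemma~\ref{L.mono} applies on $[t_n,s_n]$ for large~$n$. By Proposition~\ref{P.prof}(b), $I_b[U]-I_b[U_L]$ tends to $-NM$ along~$t_n$ and to $-\sum_iE_{v(i)}(U^i)$ along~$s_n$. As $I_b[U_L]$ converges, we obtain
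\begin{equation}\label{upper}
\sum_iE_{v(i)}(U^i)\leq NM\,.
\end{equation}

Now apply Proposition~\ref{P.seq}, backwards in time, to the family $\{U^i\}$. Along some sequence $t'_l\to-\infty$, each $U^i$ splits into $N_i$ kinks, with velocities $v_{ik}$ and centers $v_{ik}t'_l+o(|t_l'|)$. By Proposition~\ref{P.prof}(a), if we take first $l$ and then $n$ large, $u(s_n+t'_l)$ has exactly $\sum_iN_i$ transitions. But $s_n+t_l'\in[t_n,T_n]$, so $\sum_iN_i=N$. Conservation of energy and momentum and Propositions~\ref{P.prof}(b) and~\ref{P.kink}(ii) give
\[
E_{v(i)}(U^i)=\sum_{k=1}^{N_i}E_{v(i)}(\cK_{v_{ik}})\geq N_iM\,.
\]
By~\eqref{upper} equality holds throughout, so $v_{ik}=v(i)$ for all $i$ and~$k$. Hence $U^i$ is not expanding. By Theorem~\ref{T.rigid} it is a kink, necessarily of velocity~$v(i)$. Thus $N_i=1$ and each transition carries exactly one profile, which proves the claim.

The claim and Proposition~\ref{P.prof}(a) imply that
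\begin{equation}\label{drift}
x_j(s+r)-x_j(s)-v_jr\to0\qquad\text{as }n\to\infty\,,
\end{equation}
uniformly for $s,s+r\in[t_n,T_n]$ with $|r|\leq1$. Summing these increments and recalling that $x_j(t_n)/t_n\to v_j$, we get $x_j(s_n)/s_n\to v_j$. Together with the claim, this shows that $\bd(s_n)\to0$ for every choice of~$s_n$. Hence $T_n=\infty$ for large~$n$, and the claim holds along every sequence of times tending to infinity. By~\eqref{drift}, mollifying $x_j$ with an even kernel changes it by~$o(1)$ and ensures that $\dot x_j\to v_j$.

The gradient $\nabla U\in L^2_\al$ is a bounded linear function of $\ba\in\HH$. So~\eqref{res1} and the energy identity follow from Proposition~\ref{P.prof}(b), while the $L^\infty$ part of~\eqref{res2} follows from Proposition~\ref{P.prof}(a). For the $L^2$ part, write $u=h+\int a_3\,d\nu$. The first term splits into the contributions of the kinks by the argument that gave~\eqref{hsplit}. The second splits into those of the kinks plus $u_L(t)$. Finally, $\|u_L(t)\|_{L^2}\to0$, because $u_L$ belongs to $L^2(\RR^2)$ and, as in Lemma~\ref{L.holder}, is uniformly continuous in~$t$ with values in $L^2(\RR)$.
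\end{proof}

\begin{corollary}\label{C.final}
A neutral solution with $E<2M$ scatters to a vacuum, and a charged solution with $E<3M$ scatters to a single kink. A solution that is periodic in time up to a translation in~$x$ is a vacuum or a kink.
\end{corollary}

\begin{proof}
The integer $N$ is even for neutral solutions and odd for charged ones, and $NM\leq E$. A nonvacuum solution that is periodic up to translation is one of its own profiles as $t\to\infty$, and we have just shown that all such profiles are kinks.
\end{proof}

\end{document}
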